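\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\numberwithin{example}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}

\title[Analytic divisors of least growth]{Analytic divisors of least growth, mixed~Hodge~structures, and the Lefschetz~(1,1)~theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
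Every integral cohomology class of degree two on a smooth affine variety is the class of an analytic divisor, and by work of Griffiths and Cornalba--Griffiths the divisor can be taken of finite order. We determine how slowly it can grow. If the class lies in the Hodge subspace $F^1$ and has weight $w$, the least possible degree of the divisor in the ball of radius $r$ has order of magnitude $1$, $\sqrt{\log r}$ or $\log r$, according as $w=2$, $3$ or $4$. For every other class it is $r^{\lambda}$ up to powers of $\log r$, where $\lambda$ is a positive rational number given by a pole order in coherent cohomology. In particular, $F^1$ contains exactly those integral classes which come from divisors of order zero. We also give lower bounds for cycles of any codimension.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}\label{section:introduction}

Let $A\subset\CC^N$ be a smooth, closed, connected algebraic subvariety of dimension $n\ge2$. We write $x$ for a point of $\CC^N$ and put
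\begin{equation*}
d^c:=\frac{i}{4\pi}(\db-\partial),\qquad \tau:=\log(e+|x|^2),
\end{equation*}
so that $dd^c\tau$ is a Fubini--Study form. An analytic cycle on $A$ is a locally finite sum $Z=\sum n_jZ_j$ of irreducible closed analytic subsets of one dimension, with $n_j\in\ZZ$. We set $|Z|:=\sum|n_j|Z_j$. A cycle of codimension $p$ has a class in $H^{2p}(A,\ZZ)$.

\begin{definition}\label{definition:degree}
The degree at radius $r$ of a cycle $Z$ of dimension $k$ is
\begin{equation*}
\deg(Z,r):=\int_{|Z|\cap\{|x|\le r\}}(dd^c\tau)^k.
\end{equation*}
The order of $Z$ is the infimum of all $\mu>0$ with $\deg(Z,r)=O(r^\mu)$.
\end{definition}

\noindent By the theorems of Bishop \cite{Bi} and Chow, $\deg(Z,r)$ is bounded if and only if $Z$ is algebraic.

On a projective manifold, the Lefschetz $(1,1)$ theorem says which classes come from divisors. On $A$ there is no condition at all: every class in $H^2(A,\ZZ)$ comes from an effective analytic divisor \cite{Se}. The divisor is usually transcendental. An early example is Stein's curve $x_2=x_1^{i}$ in $(\CC^*)^2$, whose class is nonzero although all algebraic curves there have class zero \cite{St}.

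With the Hodge conjecture in view, Griffiths \cite{G} and Cornalba and Griffiths \cite{CG} proposed to measure how transcendental the cycles in a given class must be, and to compare the answer with Hodge theory. For divisors they proved that finite order always suffices. This leaves the following problem.
\begin{quote}
\emph{Given $c\in H^2(A,\ZZ)$, find the least growth of a divisor of class $c$.}
\end{quote}
To our knowledge, neither the least order nor the set of classes of order zero has been determined for general $A$. We solve the problem for every $A$ and $c$. Both filtrations of Deligne's mixed Hodge structure \cite{De} enter the answer. The Hodge filtration separates power growth from logarithmic growth, and the weight filtration gives the power of the logarithm.

By Hironaka's theorem, we can blow up the closure of $A$ in $\PP^N$ outside $A$ to obtain a projective manifold $X$ in which $D:=X\setminus A$ is a simple normal crossing divisor. Let $D_i$ be its components. The hyperplane at infinity pulls back to
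\begin{equation*}
H=\sum_i a_iD_i,\quad a_i\ge1,\qquad\text{and we put}\qquad\lfloor\lambda H\rfloor:=\sum_i\lfloor\lambda a_i\rfloor D_i.
\end{equation*}
There is a natural surjection $H^2(A,\CC)\to H^2(X,\cO_X)$, written $c\mapsto c^{0,2}$, whose kernel is $F^1$. The weight filtration $W_2\subset W_3\subset W_4=H^2(A,\CC)$ is topological. The space $W_2$ is the image of $H^2(X,\CC)$, and $W_3$ consists of the classes vanishing on the small two-tori which encircle the intersections $D_i\cap D_j$.

\begin{definition}\label{definition:invariants}
For $c\in H^2(A,\ZZ)$, let $w(c)$ be the least $w\in\{2,3,4\}$ such that the image of $c$ lies in $W_w$, and let
\begin{equation*}
\lambda(c):=\min\big\{\lambda\ge0:\ c^{0,2}\text{ maps to zero in }H^2(X,\cO_X(\lfloor\lambda H\rfloor))\big\}.
\end{equation*}
\end{definition}

\noindent The set is nonempty because the direct limit of these groups is the algebraic cohomology group $H^2(A,\cO_A)=0$. The minimum exists because the floor function is right continuous, and $a_i\lambda(c)\in\ZZ$ for some $i$. We have $\lambda(c)=0$ exactly when $c\in F^1$.

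\begin{theorem}\label{theorem:log}
Let $c\in H^2(A,\ZZ)$ satisfy $\lambda(c)=0$, and put $w=w(c)$. There is an effective divisor $Z$ of class $c$ with
\begin{equation*}
\deg(Z,r)=O\big((\log r)^{w/2-1}\big).
\end{equation*}
If $w=3$ or $4$, there are $\delta,r_0>0$ such that every divisor $Z$ of class $c$ satisfies
\begin{equation*}
\deg(Z,r)\ge\delta(\log r)^{w/2-1}\qquad(r\ge r_0).
\end{equation*}
\end{theorem}

\noindent The case $w=2$ is the classical Lefschetz theorem. In the other two cases, the least growth of the counting function $\int_1^r\deg(Z,t)\,dt/t$ is $(\log r)^{w/2}$. Our second result treats the remaining classes.

\begin{theorem}\label{theorem:power}
Let $c\in H^2(A,\ZZ)$ satisfy $\lambda:=\lambda(c)>0$. There is an effective divisor $Z$ of class $c$ with
\begin{equation*}
\deg(Z,r)=O\big(r^{\lambda}(\log r)^{n+3}\big).
\end{equation*}
There are $\delta,r_0>0$ such that every divisor $Z$ of class $c$ satisfies
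\begin{equation*}
\deg(Z,r)\ge\delta\, r^{\lambda}(\log r)^{-3(n-1)}\qquad(r\ge r_0).
\end{equation*}
\end{theorem}

\noindent We do not claim that the powers of $\log r$ in Theorem \ref{theorem:power} are best possible.

\begin{corollary}\label{corollary:order}
The least order of a divisor of class $c$ is attained and equals the rational number $\lambda(c)$. It is zero if and only if $c\in F^1$. As $c$ varies, it takes at most $h^{0,2}(X)$ positive values.
\end{corollary}

\begin{corollary}\label{corollary:algebraic}
If a divisor $Z$ satisfies $\liminf_{r\to\infty}\deg(Z,r)/\sqrt{\log r}=0$, then its class in $H^2(A,\ZZ)$ is the class of an algebraic divisor.
\end{corollary}

All three transcendental types of growth occur on surfaces.

\begin{example}
Embed $A=(\CC^*)^2$ by $(x_1,x_1^{-1},x_2,x_2^{-1})$. A generator of $H^2(A,\ZZ)$ has $\lambda=0$ and $w=4$, so the least growth is $\log r$. Stein's curve $\zeta\mapsto(e^{\zeta},e^{i\zeta})$ has this growth.
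\end{example}

\begin{example}
Let $A$ be the surface $x_1^3+x_2^3+x_3^3=1$. Here $X$ is a cubic surface and $D$ is an elliptic curve. Thus $\lambda=0$ for all classes, $W_2$ has dimension $6$, and $W_3=H^2(A,\CC)$ has dimension $8$. For every integral class outside $W_2$, the least growth is $\sqrt{\log r}$. Hence the threshold in Corollary \ref{corollary:algebraic} is sharp.
\end{example}

\begin{example}
Let $X\subset\PP^3$ be a smooth surface of degree $d\ge4$, transverse to the plane at infinity, with affine equation $f=0$. The form $\Omega=dx_1\wedge dx_2/f_{x_3}$ has divisor $(d-4)D$. The Serre dual of $H^2(X,\cO_X(jH))$ consists of the forms $P\Omega$ with $\deg P\le d-4-j$. So if $c^{0,2}\ne0$, then
\begin{equation*}
\lambda(c)=d-3-\min\Big\{\deg P:\ \deg P\le d-4,\ \int_Xc^{0,2}\wedge P\Omega\ne0\Big\}.
\end{equation*}
Outside a subgroup of smaller rank, every class has least order $d-3$.
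\end{example}

The obstructions persist in higher codimension.

\begin{theorem}\label{theorem:codim}
Let $Z$ be a cycle of codimension $p$ and dimension $k=n-p$, where $1\le p\le n-1$. Let $c$ be its class and put $a=\max_i a_i$. There is a $\delta>0$ such that the following hold for all large $r$.
\begin{enumerate}
\item If $c\notin F^pH^{2p}(A,\CC)$, then $\deg(Z,r)\ge\delta\, r^{1/a}(\log r)^{-3k}$.
\item If $c$ is not in the image of $H^{2p}(X,\CC)$, then $\deg(Z,r)\ge\delta\sqrt{\log r}$.
\end{enumerate}
\end{theorem}

\noindent We prove no existence statement for $p\ge2$. The analogue of the case $w=2$ of Theorem \ref{theorem:log} would be a form of the Hodge conjecture.

Several of our tools come from earlier work. Solving a $\db$-equation with poles at infinity and then producing sections by $L^2$ estimates is the strategy of \cite{G,CG}. The potential $\psi$ below is of the type used by Carlson and Griffiths \cite{CaG}, and Lemma \ref{lemma:comparison} is a version of the Chern--Levine--Nirenberg inequality \cite{CLN}. Proposition \ref{proposition:dolbeault} is related to the Dolbeault lemma with logarithmic growth of Harris and Phong \cite{HP}. On $(\CC^*)^2$, the lower bound in weight four is close to the estimate of Passare and Rullg{\aa}rd for the area of an amoeba \cite{PR}. The main additional step is Proposition \ref{proposition:representative}, which represents a class of weight $w$ by a form dominated by a plurisubharmonic function of size $\tau^{w/2}$.

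Section \ref{section:prelim} fixes metrics and states the results that we quote. Section \ref{section:forms} studies differential forms near $D$, and Section \ref{section:rep} constructs the representatives just mentioned. We prove Theorems \ref{theorem:log} and \ref{theorem:power} in Section \ref{section:proofs}, and Theorem \ref{theorem:codim} and the corollaries in Section \ref{section:rest}.

\section{Preliminaries}\label{section:prelim}

We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if also $g\lesssim f$. The value of $C$ may change from line to line. For a cycle $Z$ of dimension $k$, put
\begin{equation*}
\nu_Z(T):=\int_{|Z|\cap\{\tau\le T\}}(dd^c\tau)^k,\qquad\text{so that}\qquad\deg(Z,r)=\nu_Z\big(\log(e+r^2)\big).
\end{equation*}

A large multiple of $H$ minus a suitable exceptional divisor is ample. Thus $X$ carries an ample divisor $\sum m_iD_i$ with all $m_i\ge1$. Let $s_i$ be the canonical section of $\cO_X(D_i)$. We choose smooth Hermitian metrics such that
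\begin{equation*}
t_i:=-\log\|s_i\|^2\ge1\qquad\text{and}\qquad\omega:=\sum_im_i\,dd^ct_i\ \text{ is K\"ahler on }X.
\end{equation*}
Here each $dd^ct_i$ extends smoothly from $A$ to $X$. So does the function $\tau-\sum a_it_i$. For a large constant $M$, define
\begin{equation*}
\psi:=M\sum_im_it_i-\sum_i\log t_i,\qquad\omega_P:=dd^c\psi,\qquad\omega_C:=\omega+\sum_idt_i\wedge d^ct_i.
\end{equation*}
Then $t_i\le\psi$ and $\psi\asymp\tau$, and differentiation gives
\begin{equation}\label{equation:metrics}
\omega_P\ge\omega+\sum_it_i^{-2}dt_i\wedge d^ct_i,\qquad\omega_P\lesssim\omega_C\lesssim\tau^2\omega_P.
\end{equation}
Put $\Phi_2:=\psi$. For $w=3,4$, put $\Phi_w:=\sum_it_i^{w/2}+M'\psi^{w/2}$ with $M'$ large. Since $dd^ct_i\ge-C\omega$, we have
\begin{equation}\label{equation:Phi}
dd^c\Phi_w\gtrsim\sum_it_i^{w/2-2}dt_i\wedge d^ct_i+\psi^{w/2-1}\omega_P\qquad(w=3,4).
\end{equation}
In all three cases $\Phi_w\asymp\tau^{w/2}$ and $dd^c\Phi_w\lesssim\tau\omega_C$.

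An \emph{adapted chart} is a coordinate polydisc in $X$ in which $D=\{z_1\cdots z_l=0\}$. We number the components so that $D_i=\{z_i=0\}$ there. The \emph{basic forms} are $dz_i/z_i$ for $i\le l$, $dz_i$ for $i>l$, and their conjugates. The dual vector fields, which commute, are the \emph{basic fields}. By the coefficients of a form we mean its coefficients with respect to the basic forms.

The form $\partial t_i+dz_i/z_i$ is smooth. Hence $\omega_C$ is locally equivalent to the metric in which the basic forms are orthonormal. Unless we say otherwise, norms of forms are taken with respect to $\omega_C$. Note that $|d\tau|$ is bounded and that $\{\tau\le T\}$ has $\omega_C$-volume $O(T^n)$.

A \emph{logarithmic form} is a form on $A$ which, locally on $X$, lies in the algebra generated by the smooth forms and the $dz_i/z_i$. The following facts are due to Deligne \cite[\S\S3.1--3.2]{De}; see also \cite[Chapter 4]{PS}.

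\begin{proposition}\label{proposition:deligne}
The complex of logarithmic forms computes $H^*(A,\CC)$. The subspace $F^p$ consists of the classes of closed logarithmic forms with at least $p$ holomorphic differentials in each term. A class in $H^2(A,\CC)$ lies in $W_w$ if and only if it has a closed logarithmic representative with, locally, at most $w-2$ factors $dz_i/z_i$ in each term. It lies in $W_3$ if and only if it vanishes on all tori
\begin{equation*}
\{|z_1|=r_1,\ |z_2|=r_2,\ z_3,\dots,z_n\text{ constant}\}
\end{equation*}
in adapted charts with $l=2$.
\end{proposition}

\noindent If the closed logarithmic $2$-form $\gamma$ represents $c$, then $\gamma^{0,2}$ is smooth and $\db$-closed on $X$. Its Dolbeault class is $c^{0,2}$.

We also need the $L^2$ existence theorem in the form given by Demailly \cite{Dem}.

\begin{proposition}\label{proposition:L2}
Let $Y$ be a Stein manifold of dimension $n$ with a K\"ahler form $\omega$, not necessarily complete. Let $E$ be a holomorphic line bundle with a singular Hermitian metric whose curvature current is at least $\omega$. Then every square integrable $\db$-closed $E$-valued $(n,1)$-form is $\db$ of a square integrable $E$-valued $(n,0)$-form.
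\end{proposition}

The next lemma compares masses taken with respect to different potentials.

\begin{lemma}\label{lemma:comparison}
Let $\sigma$ be a smooth plurisubharmonic exhaustion of $A$, let $Z$ be an effective cycle of dimension $k$, and let $\Delta>0$. Let $u_1,\dots,u_k$ be smooth plurisubharmonic functions with $|u_j|\le M_j$ on $\{\sigma\le T+k\Delta\}$, where $M_j>0$. Then
\begin{equation*}
\int_{Z\cap\{\sigma\le T\}}dd^cu_1\wedge\dots\wedge dd^cu_k\le\prod_{j=1}^k\frac{4M_j}{\Delta}\int_{Z\cap\{\sigma\le T+k\Delta\}}(dd^c\sigma)^k.
\end{equation*}
\end{lemma}

\begin{proof}
Let $R$ be a closed positive current of bidimension $(1,1)$, and put $v=4M_1(\sigma-T)/\Delta-2M_1$. Then $v\le u_1-M_1$ on $\{\sigma\le T\}$ and $v\ge u_1+M_1$ on $\{\sigma=T+\Delta\}$. A regularized maximum $\tilde u$ of $u_1$ and $v$ is therefore smooth and plurisubharmonic on $U=\{\sigma<T+\Delta\}$, equals $u_1$ near $\{\sigma\le T\}$, and equals $v$ outside a compact subset of $U$. By Stokes' theorem,
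\begin{equation*}
\int_{\{\sigma\le T\}}dd^cu_1\wedge R\le\int_Udd^c\tilde u\wedge R=\frac{4M_1}{\Delta}\int_Udd^c\sigma\wedge R.
\end{equation*}
Apply this to the $k$ factors in turn, increasing $T$ by $\Delta$ each time.
\end{proof}

\section{Properties of forms near the boundary}\label{section:forms}

\begin{definition}
Let $b=(b_i)$ be real numbers indexed by the components of $D$. We define a sheaf $\cS_b$ on $X$ as follows. Its sections over $U$ are the smooth forms on $U\cap A$ whose coefficients, together with all their derivatives along basic fields, are $O(\prod_{i\le l}|z_i|^{b_i})$ locally on $U$.
\end{definition}

\noindent The basic fields of one chart are combinations of those of another, with coefficients smooth on $X$. So the definition does not depend on the charts. The sheaves $\cS_b$ are fine and are preserved by $\partial$ and $\db$. Logarithmic forms and their conjugates lie in $\cS_0$.

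\begin{lemma}\label{lemma:primitive}
Suppose that all $b_i>0$, and let $\alpha\in\Gamma(X,\cS_b)$ be closed. Then there is a $\beta\in\Gamma(X,\cS_b)$ such that $\alpha_0:=\alpha-d\beta$ has compact support in $A$. If $\gamma'$ is a smooth closed form on $A$ of complementary degree and $|\gamma'|=O(\tau^C)$, then
\begin{equation}\label{equation:period}
\int_A\gamma'\wedge\alpha=\int_A\gamma'\wedge\alpha_0.
\end{equation}
In particular, this integral depends only on the de Rham class of $\gamma'$.
\end{lemma}

\begin{proof}
Work in a small adapted chart centered at a point of $D_1$. Put $V=z_1\partial_{z_1}+\bar z_1\partial_{\bar z_1}$, and let $\phi_s$ multiply $z_1$ by $e^{-s}$. The maps $\phi_s$ preserve the basic forms. Since $b_1>0$, the operator
\begin{equation*}
K\eta:=\int_0^\infty\phi_s^*(\iota_V\eta)\,ds
\end{equation*}
preserves $\cS_b$, and Cartan's formula gives $dK+Kd=1$. Thus the stalks of $(\cS_b,d)$ at points of $D$ are exact in all degrees.

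The subsheaf of forms vanishing near $D$ has zero stalks on $D$ and the same stalks as $\cS_b$ on $A$. Its inclusion is therefore a quasi-isomorphism of complexes of fine sheaves. Taking global sections gives $\beta$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put $\chi_T:=\chi(\tau-T)$. The forms $\alpha$, $\beta$, $d\beta$ decay exponentially in $\tau$, whereas the volume grows polynomially. Hence the integrals converge, and
\begin{equation*}
\int_A\chi_T\,\gamma'\wedge d\beta=\pm\int_Ad\chi_T\wedge\gamma'\wedge\beta\longrightarrow0.\qedhere
\end{equation*}
\end{proof}

\begin{definition}
A form is \emph{small along $D_i$} if it lies locally in $\cS_b$ for some $b$ with $b_i>0$ and $b_j=0$ for $j\ne i$. Put $v_i=z_i\partial_{z_i}$. A form $\eta$ in $\cS_0$ is \emph{tame} if, for every $i\le l$ and $v\in\{v_i,\bar v_i\}$, the contraction $\iota_v\eta$ and the Lie derivative $\mathcal{L}_v\eta$ are small along $D_i$.
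\end{definition}

\noindent A change of chart alters $v_i$ by $z_i$ times a smooth combination of basic fields, so tameness does not depend on the chart. For a coefficient $f$ of $\eta$, the condition says that $v_if$ and $\bar v_if$ are small along $D_i$, and that $f$ itself is small along $D_i$ if it multiplies $dz_i/z_i$ or $d\bar z_i/\bar z_i$.

Tame forms make up an algebra which contains the smooth forms on $X$ and is preserved by $\partial$, $\db$ and conjugation. By taking a geometric mean, we see that a form which is small along both $D_i$ and $D_j$ is $O(|z_iz_j|^\epsilon)$ for some $\epsilon>0$, as are its basic derivatives.

\begin{proposition}\label{proposition:tame}
The following statements hold.
\begin{enumerate}
\item A smooth form on $X$ whose pullback to $D_j$ is zero is small along $D_j$.
\item If the coefficients of a tame form tend to $0$ as $z_j\to0$, with the other coordinates fixed off the other components of $D$, then the form is small along $D_j$.
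\item If $\eta$ is tame and small along $D_j$, then $t_j\eta$ and $\db t_j\wedge\eta$ are tame.
\item A real tame $(1,1)$-form $\eta$ on $A$ satisfies $\pm\eta\lesssim\omega_P$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), every coefficient lies in the ideal generated by $z_j$ and $\bar z_j$. In (2), each coefficient $f$ equals $\int_0^\infty\phi_s^*(v_jf+\bar v_jf)\,ds$, where $\phi_s$ now scales $z_j$.

In (3), both forms are small along $D_j$. Let $i\ne j$, and apply $\iota_v$ or $\mathcal{L}_v$ with $v\in\{v_i,\bar v_i\}$. Since $t_j+\log|z_j|^2$ is smooth, each resulting term is a form small along both $D_i$ and $D_j$, possibly multiplied by $t_j$. It is therefore small along $D_i$.

For (4), use \eqref{equation:metrics} and $|z_i|^\epsilon\lesssim t_i^{-1}$.
\end{proof}

\begin{proposition}\label{proposition:dolbeault}
Every $\db$-closed tame $(0,2)$-form on $A$ is the sum of a smooth $\db$-closed form on $X$ and $\db$ of a tame $(0,1)$-form.
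\end{proposition}

\begin{proof}
It suffices to show that the tame $(0,q)$-forms give a resolution of $\cO_X$. This resolution is then fine and contains the usual Dolbeault resolution. In degree zero, the claim is Riemann's extension theorem.

In an adapted chart, let $\varepsilon_1,\dots,\varepsilon_n$ be the basic $(0,1)$-forms and $Y_1,\dots,Y_n$ the dual fields. We use the standard induction. Suppose that the closed tame form $\eta$, of positive degree, involves only $\varepsilon_1,\dots,\varepsilon_j$. Write $\eta=\varepsilon_j\wedge\eta'+\eta''$, where $\eta'$ and $\eta''$ do not involve $\varepsilon_j$. Each coefficient $f$ of $\eta'$ is killed by $Y_i$ for $i>j$. We need a function $u$, also killed by these fields, such that $Y_ju=f$ near the center and such that the form $\tilde\eta$ with coefficients $u$ is tame. Then $\eta-\db\tilde\eta$ involves only $\varepsilon_1,\dots,\varepsilon_{j-1}$.

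Multiply $f$ by a cutoff function of $z_j$, supported in $|z_j|<1$ and equal to $1$ near $0$. If $j>l$, let $u$ be the Cauchy transform of $f$ in $z_j$. This operation commutes with the basic fields and preserves all the bounds.

If $j\le l$, then $f$ is small along $D_j$. We take the Cauchy transform of $f/\bar z_j$, which is the multiplicative convolution
\begin{equation*}
u(z_j)=(G*f)(z_j):=\frac1\pi\int_{\CC^*}G(y)f(z_j/y)\,\frac{d^2y}{|y|^2},\qquad G(y):=\frac1{y-1}.
\end{equation*}
Again this commutes with the basic fields. Suppose that $F$ is supported in $|z_j|<1$ and that $|F|\le B|z_j|^\epsilon$ with $0<\epsilon<1$. Then
\begin{equation}\label{equation:cauchy}
|G*F|\lesssim B\int_{|\zeta|<1}\frac{|\zeta|^{\epsilon-1}}{|z_j-\zeta|}\,d^2\zeta\lesssim B.
\end{equation}
This shows that $u$ lies in $\cS_0$. Now let $i\ne j$. Any basic derivative of $f$ (or $f$ itself) which is small along $D_i$ is $O(|z_iz_j|^\epsilon)$. So by \eqref{equation:cauchy}, its transform is small along $D_i$.

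It remains to treat $v_ju$ and $\bar v_ju$. The latter equals $f$. If $F$ has mean zero on each circle $|z_j|=\text{const}$, we may add to $G$ the indicator function of $|y|<1$. The new kernel is $O(|y|)$ at $0$ and $O(|y|^{-1})$ at $\infty$, and hence $|G*F|\lesssim B|z_j|^\epsilon$. Apply this to $F=(v_j-\bar v_j)f$ and its basic derivatives. We conclude that $v_ju$ is small along $D_j$.
\end{proof}

\section{Representatives of type $(1,1)$}\label{section:rep}

\begin{proposition}\label{proposition:representative}
Let $c\in H^2(A,\ZZ)$ and $w=w(c)$. There are a smooth $\db$-closed $(0,2)$-form $\gamma^{0,2}$ on $X$ representing $c^{0,2}$ and a smooth real $(1,1)$-form $\Theta_1$ on $A$ such that
\begin{equation*}
\pm\Theta_1\lesssim dd^c\Phi_w
\end{equation*}
and such that $\Theta_1+\gamma^{0,2}+\overline{\gamma^{0,2}}$ is closed and represents $c$ in $H^2(A,\RR)$.
\end{proposition}

Choose a closed logarithmic representative $\gamma$ of $c$ with at most $w-2$ logarithmic factors, and put $\varphi:=\overline{\gamma^{2,0}}$. Then $\db\varphi=0$. We first remove the singularities of $\varphi$.

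\begin{lemma}\label{lemma:xi}
There is a $(0,1)$-form $\xi$ on $A$ such that $\varphi-\db\xi$ is smooth on $X$, $|d\xi|=O(\tau)$, and $\pm\Re\partial\xi\lesssim dd^c\Phi_w$.
\end{lemma}

\begin{proof}
By Propositions \ref{proposition:dolbeault} and \ref{proposition:tame}(4), it is enough to make $\varphi-\db\xi$ tame. If $w=2$, take $\xi=0$. In the rest of the proof, ``smooth'' means smooth on $X$.

Suppose that $w=3$. A partition of unity gives
\begin{equation*}
\varphi=\sum_j\db t_j\wedge\eta_j+\varphi_0
\end{equation*}
with $\eta_j$ and $\varphi_0$ smooth. Contract the equation $\db\varphi=0$ with $\bar v_j$ and let $z_j\to0$. This shows that the pullback of $\eta_j$ to $D_j$ is $\db$-closed.

Since $D_j$ is compact and K\"ahler, this pullback is the sum of a $d$-closed $(0,1)$-form and a $\db$-exact form. So there is a smooth function $g_j$ such that $h_j:=\eta_j-\db g_j$ has $d$-closed pullback to $D_j$. By Proposition \ref{proposition:tame}(1) and (3), the forms $t_j\partial h_j$ and $t_j\db h_j$ are tame. Put $\xi:=\sum_j(t_jh_j-g_j\db t_j)$. Then
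\begin{align*}
\varphi-\db\xi&=\varphi_0-\sum_jt_j\db h_j,\\
\partial\xi&=\sum_j\big(\partial t_j\wedge h_j-\partial g_j\wedge\db t_j\big)+\sum_j\big(t_j\partial h_j-g_j\partial\db t_j\big).
\end{align*}
The first line and the last sum are tame. For a smooth $(0,1)$-form $h$, the Cauchy--Schwarz inequality and \eqref{equation:Phi} give
\begin{equation}\label{equation:mixed}
\pm\Re(\partial t_j\wedge h)\lesssim t_j^{-1/2}dt_j\wedge d^ct_j+t_j^{1/2}\omega\lesssim dd^c\Phi_3.
\end{equation}
This bounds the remaining terms.

Suppose that $w=4$. Now
\begin{equation*}
\varphi=\sum_{i<j}f_{ij}\,\db t_i\wedge\db t_j+\sum_j\db t_j\wedge\eta_j+\varphi_0
\end{equation*}
with $f_{ij}$, $\eta_j$, $\varphi_0$ smooth. Contract $\db\varphi=0$ with $\bar v_i$ and $\bar v_j$, and let $z_i,z_j\to0$. We find that $f_{ij}$ is holomorphic on the compact manifold $D_i\cap D_j$, and hence locally constant there. Choose a smooth function $g_{ij}$ which is locally constant near $D_i\cap D_j$ and agrees with $f_{ij}$ on $D_i\cap D_j$. Put
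\begin{equation*}
\xi_1:=\sum_{i<j}g_{ij}\,t_i\,\db t_j.
\end{equation*}
The function $f_{ij}-g_{ij}$ is the sum of a smooth function vanishing on $D_i$ and one vanishing on $D_j$. Each of $\partial g_{ij}$ and $\db g_{ij}$ is the sum of a smooth form vanishing near $D_i$ and one vanishing near $D_j$. By Proposition \ref{proposition:tame}(1) and (3), it follows that
\begin{equation*}
\varphi-\db\xi_1=\sum_j\big(\db t_j\wedge\eta_j'+t_j\kappa_j\big)+\varphi_0,
\end{equation*}
with $\eta_j'$ tame and $\kappa_j$ smooth. Put $\xi:=\xi_1+\sum_jt_j\eta_j'$ and $\varrho_j:=\kappa_j-\db\eta_j'$. Then $\varrho_j$ is tame and
\begin{equation}\label{equation:remainder}
\varphi-\db\xi=\varphi_0+\sum_jt_j\varrho_j.
\end{equation}

The right side of \eqref{equation:remainder} is $\db$-closed. Apply $\iota_{\bar v_j}\db$ to it and let $z_j\to0$ away from the other components of $D$. The term $(\iota_{\bar v_j}\db t_j)\varrho_j$ equals $-\varrho_j+o(1)$, and every other term is $O(t_j|z_j|^\epsilon)$. So the coefficients of $\varrho_j$ tend to zero. By Proposition \ref{proposition:tame}(2) and (3), the form \eqref{equation:remainder} is tame.

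Finally, the decomposition of $\partial g_{ij}$ shows that $\partial\xi$ is the sum of a form in $\cS_0$ and of terms $t_j\cdot(\text{tame})$. Therefore $\pm\Re\partial\xi\lesssim\omega_C+\psi\omega_P\lesssim dd^c\Phi_4$. In both cases, the bound on $|d\xi|$ is clear from the formulas.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:representative}]
Since $c$ is real, both $\gamma$ and $\bar\gamma-d\xi$ represent $c$. Their $(0,2)$-parts are the smooth forms $\gamma^{0,2}$ and $\varphi-\db\xi$. A smooth $\db$-closed $(n,n-2)$-form $\alpha$ on $X$ is closed and lies in $\cS_{(1,\dots,1)}$. So Lemma \ref{lemma:primitive} gives
\begin{equation*}
\int_X\gamma^{0,2}\wedge\alpha=\int_X(\varphi-\db\xi)\wedge\alpha.
\end{equation*}
By Serre duality, the two forms have the same Dolbeault class. After adding a smooth form to $\xi$, we may assume that $\varphi-\db\xi=\gamma^{0,2}$. Then
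\begin{equation*}
\Re(\gamma-d\xi)=\Theta_1+\gamma^{0,2}+\overline{\gamma^{0,2}},\qquad\Theta_1:=\Re(\gamma^{1,1}-\partial\xi).
\end{equation*}
It remains to bound $\Re\gamma^{1,1}$. If $w=2$, it is smooth. If $w=4$, it is bounded by a multiple of $\omega_C$. If $w=3$, write $\gamma^{1,1}$ as a smooth form plus terms $\partial t_j\wedge h$ with $h$ smooth, and use \eqref{equation:mixed}.
\end{proof}

\section{Proofs of Theorems \ref{theorem:log} and \ref{theorem:power}}\label{section:proofs}

\subsection{Preliminaries}
We begin by passing from a $(1,1)$-form to a divisor.

\begin{proposition}\label{proposition:divisor}
Let $c\in H^2(A,\ZZ)$, and let $\Theta$ be a smooth closed real $(1,1)$-form representing $c$ in $H^2(A,\RR)$. Suppose that $\pm\Theta\le dd^c\Phi$ for a smooth function $\Phi\ge0$, and put $M(T):=\sup_{\tau\le T}\Phi$. Then there is an effective divisor $Z$ of class $c$ such that, for large $T$,
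\begin{align}
\nu_Z(T)&\lesssim 1+M(CT)/T,\label{equation:upper-slow}\\
\nu_Z(T)&\lesssim T^{n-1}\big(T+M(T+C)\big).\label{equation:upper-fast}
\end{align}
\end{proposition}

\begin{proof}
Since $A$ is Stein, $c$ is the Chern class of a holomorphic line bundle $L$. Also, every exact real $(1,1)$-form on $A$ is $dd^c$-exact. So $L$ has a smooth metric $h$ with Chern form $\Theta$.

Take coordinates $y$ centered at a point $o\in A$, a local holomorphic frame $s_0$ of $L$, and a cutoff function $\kappa$ equal to $1$ near $o$. Give $L\otimes K_A^{-1}$ the metric induced by $h$ and $\omega$, multiplied by
\begin{equation*}
\exp\big(-\Phi-C\psi-n\kappa\log|y|^2\big).
\end{equation*}
The Ricci form of $\omega$ is smooth on $X$, so the curvature is at least $\omega$ when $C$ is large. Proposition \ref{proposition:L2} gives a square integrable solution of $\db f=\db(\kappa s_0)$. It is holomorphic near $o$, and the singular weight forces $f(o)=0$. Thus $s:=\kappa s_0-f$ is a nonzero holomorphic section of $L$ with
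\begin{equation*}
\int_A|s|_h^2\,e^{-\Phi-C\psi}\,\omega^n<\infty.
\end{equation*}
Let $Z$ be its divisor, which has class $c$, and put $u:=\log|s|_h^2+\Phi$. By the Poincar\'e--Lelong formula,
\begin{equation*}
dd^cu=[Z]-\Theta+dd^c\Phi\ge[Z].
\end{equation*}
In particular, $e^u$ is plurisubharmonic.

Fix a finite cover of $X$ by relatively compact subsets of adapted charts. For small $\epsilon>0$, the coordinate ball of radius $\epsilon e^{-\tau(x)}$ about $x\in A$ lies in $A$, and $\tau$ varies by $O(1)$ on it. The mean value inequality on this ball gives
\begin{equation}\label{equation:pointwise}
u(x)\le2M\big(\tau(x)+C\big)+C\tau(x).
\end{equation}

A generic linear projection $\pi:A\to\CC^n$ is finite and satisfies $|x|\lesssim1+|\pi(x)|$. Let $\sigma$ be the pullback of a smooth plurisubharmonic function on $\CC^n$ which equals $\log|\cdot|^2$ outside a ball. Then $\sigma=\tau+O(1)$, and $(dd^c\sigma)^n$ has compact support.

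Let $S$ be large and $\Delta\ge1$. Choose a smooth convex function $g$ with $g'=-1$ on $(-\infty,S+\Delta]$ and $g=0$ on $[S+2\Delta,\infty)$. Let $B\ge1$ be an upper bound for $u$ on $\{\sigma\le S+2\Delta\}$. Then
\begin{align*}
\Delta\int_{Z\cap\{\sigma\le S\}}(dd^c\sigma)^{n-1}
&\le\int_Ag(\sigma)\,dd^cu\wedge(dd^c\sigma)^{n-1}\\
&=\int_A(u-B)\big(g''\,d\sigma\wedge d^c\sigma+g'\,dd^c\sigma\big)\wedge(dd^c\sigma)^{n-1}\\
&\le\int_A(B-u)(dd^c\sigma)^n\lesssim B.
\end{align*}
Combine this with \eqref{equation:pointwise} and with Lemma \ref{lemma:comparison} for $u_j=\tau$. For $1\le\Delta\le T$ we obtain
\begin{equation*}
\nu_Z(T)\lesssim T^{n-1}\Delta^{-n}\big(T+M(T+C\Delta)\big).
\end{equation*}
The choices $\Delta=T$ and $\Delta=1$ give the two estimates.
\end{proof}

The next three lemmas give the lower bounds. In each of them, $Z$ is a cycle of dimension $k\ge1$ and $\gamma$ is a closed logarithmic form representing its class $c$. Thus $\int_Z\alpha_0=\int_A\gamma\wedge\alpha_0$ for every closed $2k$-form $\alpha_0$ with compact support. The constants and the range of $T$ do not depend on the choice of $Z$ in its class.

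\begin{lemma}\label{lemma:lower-power}
Let $\mu>0$ and $b_i\ge\mu a_i$. Suppose that there is a closed $2k$-form $\alpha\in\Gamma(X,\cS_b)$ with no component of type $(k,k)$ and with $\int_A\gamma\wedge\alpha=1$. Then $\nu_Z(T)\gtrsim e^{\mu T/2}T^{-3k}$ for large $T$.
\end{lemma}

\begin{proof}
Take $\beta$, $\alpha_0$ and $\chi_T$ as in Lemma \ref{lemma:primitive}. Then $|\beta|\lesssim e^{-\mu\tau/2}$. By type, $\alpha$ restricts to zero on $Z$. So for large $T$,
\begin{equation*}
1=\int_Z\chi_T\,\alpha_0=-\int_Z\chi_T\,d\beta=\int_Zd\chi_T\wedge\beta\lesssim e^{-\mu T/2}\int_{|Z|\cap\{\tau\le T+1\}}\omega_C^k.
\end{equation*}
By \eqref{equation:metrics} and Lemma \ref{lemma:comparison}, with $\sigma=\tau$, $u_j=\psi$ and $\Delta=1$, the last integral is $\lesssim T^{3k}\nu_Z(T+1+k)$.
\end{proof}

\begin{lemma}\label{lemma:lower-three}
If $c$ is not in the image of $H^{2n-2k}(X,\CC)$, then $\nu_Z(T)\gtrsim T^{1/2}$ for large $T$.
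\end{lemma}

\begin{proof}
The restriction map is dual to $H^{2k}_c(A,\CC)\to H^{2k}(X,\CC)$. Hence there is a smooth form $\beta$ on $X$ such that $d\beta$ has compact support in $A$ and $\int_A\gamma\wedge d\beta=1$. For large $T$, Stokes' theorem with the cutoff $\chi(\psi/T-1)$ gives
\begin{equation*}
1=\int_Zd\beta=-\frac1T\int_Z\chi'(\psi/T-1)\,d\psi\wedge\beta.
\end{equation*}
The integrand is supported where $T\le\psi\le2T$, and $\beta$ is bounded with respect to $\omega$. In this region we have, as measures on the regular part of $Z$,
\begin{equation*}
|d\psi\wedge\beta|\lesssim\big(T^{-1/2}d\psi\wedge d^c\psi+T^{1/2}\omega\big)\wedge\omega^{k-1}\lesssim dd^c(\psi^{3/2})\wedge\omega_P^{k-1}.
\end{equation*}
Lemma \ref{lemma:comparison} with $\sigma=\tau$ and $\Delta=T$ now yields $1\lesssim T^{-1/2}\nu_Z(CT)$.
\end{proof}

\begin{lemma}\label{lemma:lower-four}
If $Z$ is a divisor and $w(c)=4$, then $\nu_Z(T)\gtrsim T$ for large $T$.
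\end{lemma}

\begin{proof}
Choose an adapted chart with $l=2$ in which $c$ is nonzero on the tori of Proposition \ref{proposition:deligne}. These tori are all homologous. Put $y_j=-\log|z_j|^2$ for $j=1,2$. Let $\rho$ be a bump function on $[1,2]$ with integral $1$. Let $\vartheta$ be a nonnegative, compactly supported form of top degree in $z_3,\dots,z_n$ with integral $1$; if $n=2$, take $\vartheta=1$. For large $T$, the form
\begin{equation*}
\alpha_0:=T^{-2}\rho(y_1/T)\rho(y_2/T)\,dy_1\wedge dy_2\wedge\vartheta
\end{equation*}
is closed and has compact support in $A$. By Fubini's theorem, $\int_A\gamma\wedge\alpha_0$ is, up to sign, the value of $c$ on a torus. This is a nonzero integer.

Only the $(1,1)$-part of $dy_1\wedge dy_2$ contributes to the integral over $Z$. It is bounded above and below by multiples of $\omega_C$, and $\omega_C\lesssim dd^c\Phi_4$. Therefore
\begin{equation*}
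1\le\Big|\int_Z\alpha_0\Big|\lesssim T^{-2}\int_{|Z|\cap\{\tau\le CT\}}dd^c\Phi_4\wedge\omega_P^{n-2}\lesssim T^{-1}\nu_Z(C'T),
\end{equation*}
where the last step is Lemma \ref{lemma:comparison} with $\Delta=T$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:log}}
Take $\Theta_1$ and $\gamma^{0,2}$ from Proposition \ref{proposition:representative}. Since $\lambda(c)=0$, we have $\gamma^{0,2}=\db\zeta$ for a smooth $(0,1)$-form $\zeta$ on $X$. Subtracting $d(\zeta+\bar\zeta)$ from the representative of $c$ leaves the closed real $(1,1)$-form
\begin{equation}\label{equation:Theta}
\Theta:=\Theta_1-2\Re\partial\zeta.
\end{equation}
It satisfies $\pm\Theta\le C\,dd^c\Phi_w$. We apply Proposition \ref{proposition:divisor} with $\Phi=C\Phi_w$, for which $M(T)\lesssim T^{w/2}$. Then \eqref{equation:upper-slow} gives $\nu_Z(T)\lesssim T^{w/2-1}$. The lower bounds are Lemmas \ref{lemma:lower-three} and \ref{lemma:lower-four}.\qed

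\subsection{Proof of Theorem \ref{theorem:power}}
We start with the lower bound. Put $e_i:=\lceil\lambda a_i\rceil-1\ge0$ and $E:=\sum e_iD_i$. Then $E=\lfloor\lambda'H\rfloor$ for $\lambda'$ slightly less than $\lambda$. So the image of $c^{0,2}$ in $H^2(X,\cO_X(E))$ is not zero. By Serre duality, there is a smooth $\db$-closed $(n,n-2)$-form $\alpha$ with values in $\cO_X(-E)$ such that
\begin{equation*}
\int_A\gamma\wedge\alpha=\int_X\gamma^{0,2}\wedge\alpha=1.
\end{equation*}
As a form on $A$, $\alpha$ is closed. Locally it is divisible by $z_1^{e_1}\cdots z_l^{e_l}\,dz_1\wedge\dots\wedge dz_n$. It therefore lies in $\cS_b$ with $b_i=e_i+1\ge\lambda a_i$. Lemma \ref{lemma:lower-power} with $\mu=\lambda$ and $k=n-1$ gives the bound, because $e^{T/2}\asymp r$.

For the upper bound, take $\Theta_1$ and $\gamma^{0,2}$ from Proposition \ref{proposition:representative}. By the definition of $\lambda$, we have $\gamma^{0,2}=\db\zeta$, where $\zeta$ is a smooth $(0,1)$-form with values in $\cO_X(\lfloor\lambda H\rfloor)$. As a form on $A$, $\zeta$ lies in $\cS_b$ with $b_i=-\lambda a_i$. Hence $|\partial\zeta|\lesssim e^{\lambda\tau/2}$. Formula \eqref{equation:Theta} again defines a closed real $(1,1)$-form representing $c$, and \eqref{equation:metrics} gives
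\begin{equation*}
\pm\Theta\lesssim e^{\lambda\tau/2}\omega_C\lesssim\tau^2e^{\lambda\tau/2}\omega_P.
\end{equation*}

Choose a smooth convex function $g$ with $g=0$ on $(-\infty,-1]$ and $g'=1$ on $[0,\infty)$, and put
\begin{equation*}
\Phi:=\sum_{j\ge1}j^3e^{\lambda j/2}\,g\big(\tau+\psi/j-j\big).
\end{equation*}
Every term is plurisubharmonic. Since $0\le\psi\lesssim\tau$, only the terms with $j\le\tau+C$ can be nonzero. Thus $\Phi$ is smooth and $\Phi\lesssim\tau^4e^{\lambda\tau/2}$. At any point, the term with $j=\lfloor\tau\rfloor$ shows that
\begin{equation*}
dd^c\Phi\gtrsim\tau^2e^{\lambda\tau/2}\omega_P.
\end{equation*}
Apply Proposition \ref{proposition:divisor} to a multiple of $\Phi$. Then \eqref{equation:upper-fast} gives $\nu_Z(T)\lesssim T^{n+3}e^{\lambda T/2}$.\qed

\section{Proofs of Theorem \ref{theorem:codim} and the corollaries}\label{section:rest}

\subsection{Proof of Theorem \ref{theorem:codim}}
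Part (2) is Lemma \ref{lemma:lower-three}.

For part (1), let $\mathcal{E}$ be the complex of global logarithmic forms. Let $\mathcal{E}_0$ be the subcomplex of those which are locally $z_1\cdots z_l$ times a logarithmic form. Integration over $A$ gives a pairing of the complexes
\begin{equation*}
\mathcal{E}/F^p\mathcal{E}\qquad\text{and}\qquad F^{n-p+1}\mathcal{E}_0.
\end{equation*}
On the graded pieces for $F$, it induces Serre duality between the cohomology of $\Omega_X^j(\log D)$ and that of $\Omega_X^{n-j}(\log D)(-D)$. By the five lemma, it is perfect on cohomology.

Let the closed logarithmic form $\gamma$ represent $c$. If $c\notin F^p$, then $\gamma$ has nonzero class in $H^{2p}(\mathcal{E}/F^p\mathcal{E})$. So there is a closed $2k$-form $\alpha\in F^{k+1}\mathcal{E}_0$ with $\int_A\gamma\wedge\alpha=1$. This form lies in $\cS_{(1,\dots,1)}$ and has no component of type $(k,k)$. Now apply Lemma \ref{lemma:lower-power} with $\mu=1/a$.\qed

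\subsection{Proof of Corollary \ref{corollary:order}}
The first two statements follow from Theorems \ref{theorem:log} and \ref{theorem:power}. The kernels of the maps
\begin{equation*}
H^2(X,\cO_X)\longrightarrow H^2(X,\cO_X(\lfloor\lambda H\rfloor))
\end{equation*}
increase with $\lambda$, and they jump at each positive value of $\lambda(c)$. There are at most $h^{0,2}(X)$ jumps.\qed

\subsection{Proof of Corollary \ref{corollary:algebraic}}
Let $c$ be the class of $Z$. The lower bound in Theorem \ref{theorem:power} forces $\lambda(c)=0$, and the lower bound in Theorem \ref{theorem:log} then forces $w(c)=2$. By the upper bound in Theorem \ref{theorem:log}, $c$ is the class of an effective divisor of bounded degree. Such a divisor is algebraic.\qed

\end{document}
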